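# The sharp threshold for strong regularisation by noise in reaction–diffusion systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study reaction–diffusion systems on the circle, driven by nondegenerate multiplicative space–time white noise, with drift in the Besov–Hölder space $C^\alpha$. We prove strong existence and pathwise uniqueness for every $\alpha>-2$. For $\alpha\le-3/2$ an explicit quadratic counterterm must in general be subtracted; none is needed if $\alpha>-3/2$ or if the equation is scalar. For every $\alpha<-2$ we construct an autonomous system with additive noise that has a unique weak solution and no strong solution.

## 1 Introduction

We ask how singular the drift in the system
$$
(\partial_t-\Delta)u=b(u)+\sigma(u)\xi,\qquad u|_{t=0}=u_0, \tag{1.1}
$$
can be if the solution is to remain a function of the noise. Here $u:[0,1]\times\mathbb T\to\mathbb R^m$, $\mathbb T=\mathbb R/\mathbb Z$, $\xi$ is space–time white noise, and $\sigma$ is regular and invertible. We show that the threshold in the scale $b\in C^\alpha$ is $\alpha=-2$.

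The finite-dimensional theory goes back to [Zvo, Ver]; see also [Dav07, CG]. For the scalar equation (1.1), measurable drifts were treated by Gyöngy and Pardoux [GP] with additive noise, and in [BGP] with multiplicative noise. Both works use Girsanov's theorem and comparison. Athreya, Butkovsky, Lê and Mytnik [ABLM] reached distributional drifts by stochastic sewing [Lê]. For additive noise they obtained strong well-posedness when $\alpha>-1$ (and in some borderline spaces, which include measures), and weak existence when $\alpha>-3/2$. Butkovsky and Mytnik [BM] proved uniqueness in law in the latter range. Our starting point is the work of Dareiotis, Holland and Lê [DHL], who established strong well-posedness with multiplicative noise for $\alpha>-1$ and $\sigma\in C^4$.

The exponent $-1$ is the Catellier–Gubinelli exponent $1-1/(2H)$ for fractional SDEs [CG], evaluated at the time regularity $H=1/4$ of the stochastic heat equation. Hess-Childs and Rowan [HR] showed that planar SDEs with time-dependent drift can be completely unstable below this exponent. One might therefore expect $-1$ to be optimal for systems. We find instead three regimes.

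- For $\alpha>-3/2$, the system is strongly well posed as it stands.
- For $-2<\alpha\le-3/2$, solutions of the mollified equations can diverge. They converge in probability once a counterterm is subtracted, and the limiting equation is strongly well posed. For $m=1$ no subtraction is needed.
- For $\alpha<-2$, strong solutions may fail to exist, even when the counterterm is finite.

To our knowledge, no well-posedness result in any sense was available for general $b\in C^\alpha$ with $\alpha\le-3/2$. We need only $\sigma\in C^2$, but we assume more of $u_0$ than [DHL] does. The endpoint $\alpha=-2$ is not treated. Our counterexample has nine components, so it says nothing about sharpness for $m=1$.

Section 2 fixes notation, and Section 3 states the results and outlines the method. Section 4 collects martingale and Gaussian estimates. Section 5 computes the conditional mean of the drift, and Section 6 deduces bounds that are uniform over smooth approximations. Section 7 compares two solutions. Well-posedness is proved in Section 8 and sharpness in Section 9.

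## 2 Notation

The filtration $(\mathscr F_t)$ satisfies the usual conditions, and $\xi$ is an $\mathbb R^m$-valued $(\mathscr F_t)$-white noise. The filtration may be larger than that of $\xi$. For a time or stopping time $s$ we write $\mathbb E^s=\mathbb E(\cdot\,|\mathscr F_s)$ and $\|X\|_{p|s}=(\mathbb E^s|X|^p)^{1/p}$. **We set $\mathbb E^s=0$ for $s<0$.** From now on $H=L_2(\mathbb T;\mathbb R^m)$.

The heat kernels on $\mathbb R$ and $\mathbb T$ are $q_t$ and $p_t$, and $P_t$ is the heat semigroup on $\mathbb T$. For $h\le1$ put $\mathsf v(h)=\int_0^h\|p_r\|_{L_2}^2dr\asymp h^{1/2}$. For a space–time function $f$ let
$$
f_{s,t}=f_t-P_{t-s}f_s,\qquad [\![f]\!]_\beta=\sup_{s<t}\,(t-s)^{-\beta}\|f_{s,t}\|_\infty .
$$
The $\kappa$-Hölder seminorm on $\mathbb T$ is $[z]_\kappa$, and $C^{1/2-}=\bigcap_{\kappa<1/2}C^\kappa(\mathbb T)$.

Let $\lambda_j=2^j$. A distribution on $\mathbb R^m$ has Littlewood–Paley decomposition $b=\sum_{j\ge0}b_j$. The block $b_0$ has spectrum in $\{|k|\le2\}$, and $b_j$, $j\geq 1$, has spectrum in $\{\lambda_j/2\le|k|\le2\lambda_j\}$. We put $\|b\|_{C^\alpha}=\sup_j\lambda_j^\alpha\|b_j\|_\infty$ for $\alpha<0$. Functions in $C^2$ or $C^\infty$ are bounded together with their derivatives.

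Given $\delta$ from Assumption 3.1, we take $\varepsilon>0$ with $\varepsilon/\delta$ sufficiently small and set
$$
\gamma=\tfrac12-\varepsilon,\qquad N(z)=1+[z]_\gamma,\qquad \tau_j=\lambda_j^{\varepsilon-4}.
$$
Constants in $\lesssim$ may depend on the fixed parameters and on integrability exponents. They depend on $b,g$ only through bounds on the norms in Assumption 3.1. When $j$ is fixed we write $\lambda=\lambda_j$, and $X\lessapprox Y$ means $X\lesssim\lambda^{C\varepsilon}Y$ with an absolute constant $C$.

## 3 Formulation and main results

### 3.1 Formulation and main results

**Assumption 3.1.** For some $\delta\in(0,1/4)$, $b\in C^{-2+\delta}(\mathbb R^m;\mathbb R^m)$ and $g\in C^{-1+\delta}(\mathbb R^m;\mathbb R^m)$. The function $\sigma:\mathbb R^m\to\mathbb R^{m\times m}$ satisfies $\|\sigma\|_{C^2}\le\Lambda$ and $\|\sigma^{-1}\|_\infty\le\Lambda$. The initial condition $u_0\in C^{1/2-}$ is deterministic.

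Fix an integer $K$ with $2^K\ge4\Lambda^2$, and let $\tilde b_j=\sum_{i\ge1,\,|i-j|\le K}b_i$. For an invertible matrix $S$, let $\Delta_S^{-2}$ be the Fourier multiplier with symbol $|S^{\mathsf T}k|^{-4}$. Define $c_0=0$ and
$$
c_j(a)=16\,\nabla b_j(a)\,\big(\Delta_{\sigma(a)}^{-2}\tilde b_j\big)(a)\quad(j\ge1),\qquad B_j=b_j+g_j-c_j . \tag{3.1}
$$
The *counterterm* is $c[b]=\sum_jc_j$. The series converges for smooth $b$ but not in general. The distribution $g$ accounts for the freedom to change the counterterm by a finite amount. Bernstein's inequalities give
$$
\|\nabla^kb_j\|_\infty\lesssim\lambda_j^{2+k-\delta}\quad(k\ge0),\qquad \|\nabla^k(g_j-c_j)\|_\infty\lesssim\lambda_j^{1+k-\delta}\quad(k=0,1). \tag{3.2}
$$

**Definition 3.2.** A continuous adapted random field $u$ is a *renormalised solution* with data $(b,g)$ if the following two conditions hold.

1. For all $p\ge2$ and $\varepsilon>0$,
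$$
A_j:=\sup_{h\ge\tau_j}\ \sup_{r,y}\ h^{1/4}\big\|\mathbb E^{r-h}B_j(u_r(y))\big\|_{L_p}=O(\lambda_j^{-\delta/2}). \tag{3.3}
$$
2. With $V_t(x)=\int_0^t\int_{\mathbb T}p_{t-r}(x-y)\sigma(u_r(y))\xi(dy,dr)$,
$$
u_t=P_tu_0+\sum_{j\ge0}\int_0^tP_{t-r}B_j(u_r)\,dr+V_t . \tag{3.4}
$$

Condition (3.3) says that $c_j$ really cancels the mean of $b_j(u)$. It implies that the series in (3.4) converges uniformly; see (5.1). For $b,g\in C^\infty$, the *classical solution* means the mild solution of (1.1) with the Lipschitz drift $b+g-c[b]$.

**Theorem 3.3 (Well-posedness).** Under Assumption 3.1 there is a renormalised solution $u$ adapted to the filtration of $\xi$. Any other renormalised solution with the same data, noise and initial condition equals $u$ almost surely. If $b^n,g^n\in C^\infty$ and $(b^n,g^n)\to(b,g)$ in $C^{-2+\delta}\times C^{-1+\delta}$, then the solutions of
$$
(\partial_t-\Delta)u^n=\big(b^n+g^n-c[b^n]\big)(u^n)+\sigma(u^n)\xi,\qquad u^n_0=u_0,
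$$
converge to $u$ in probability, uniformly on $[0,1]\times\mathbb T$.

Mollifications converge in these norms after a decrease of $\delta$. By uniqueness, decreasing $\delta$ does not change $u$.

**Corollary 3.4 (When the counterterm is needed).** Let $\sigma,u_0$ be as above, and let $u^n$ solve the unrenormalised equation (1.1) with drift $b^n\in C^\infty$.

(i) Suppose that $\alpha>-3/2$, or that $m=1$ and $\alpha>-2$. If $b^n\to b$ in $C^\alpha$, then $u^n$ converges uniformly in probability, and the limit does not depend on the approximating sequence.

(ii) For $m=2$ and $\sigma=I$, there is a sequence $(b^n)$, bounded in $C^{-3/2}$ and convergent in $C^\alpha$ for all $\alpha<-3/2$, such that $u^n_t-(0,8nt)$ converges uniformly in probability.

The drift in the next theorem is smooth outside a linear subspace $\mathcal S$. A *solution* there is a continuous adapted field that starts from $u_0$, avoids $\mathcal S$ at positive times, and satisfies the usual mild equation on $[s,1]$ for every $s>0$.

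**Theorem 3.5 (Sharpness).** Let $\alpha<-2$, $m=9$ and $\sigma=I$. There are $u_0\in C^{1/2-}$ and $b\in C^\alpha$, with $b$ smooth outside a subspace $\mathcal S$ of codimension seven and $c[b]\in C^\infty$, such that (1.1) has a weak solution, unique in law, but no strong solution. In particular, pathwise uniqueness fails, and the solutions of the mollified equations do not converge in probability.

### 3.2 Overview of the proofs

The exponents have a simple heuristic explanation. The field $\nabla b_j(u)$ has size $\lambda^{1-\alpha}$ and decorrelates over times $\lambda^{-4}$ and distances $\lambda^{-2}$. Averaging in time leaves $\lambda^{-1-\alpha}$, which gives the threshold $-1$. Averaging in space as well leaves $\lambda^{-2-\alpha}$. Separately, $b_j$ changes the local law of $u$ by a relative amount $\lambda^{-3-\alpha}$. Thus $b_j(u)$ acquires a mean of order $\lambda^{-3-2\alpha}$, which is $c_j$.

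The proof of Theorem 3.3 has three steps.

1. We compute $\mathbb E^sB_j(u_r)$ up to a remainder that is summable in $j$. We bound only the size of this remainder.
2. This shows that, over a time $h$, a solution stays within $h^{1/2+\delta/16}$ of the driftless flow. That is enough to transfer the strong Feller property of the driftless equation. The remainder thereby becomes a Lipschitz function of the state.
3. We estimate the difference of two solutions. Spatial averaging is needed only for one Gaussian term, where it comes from the Itô isometry.

Several ingredients are borrowed. Comparison with the driftless flow comes from [DHL]. Lemma 4.1 is an elementary form of stochastic sewing with shifted conditioning [Lê, Ger]. Deducing uniqueness from a one-step error $o(h)$ is Davie's argument [Dav08]. Resonant products of the drift appear for Brownian SDEs in [DD, CC], and [KP] shows that in that setting the notion of solution must contain information about them.

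The counterexample passes a perturbation through infinitely many time intervals accumulating at zero, as in Tsirelson's example [Tsi]. Amplifying it by a central limit theorem is the mechanism of [HR]. Here the randomness in that theorem comes from the noise, and additional components serve as a clock that makes the drift autonomous.

## 4 Preliminaries

### 4.1 Martingale estimates

**Lemma 4.1.** Let $X$ be a measurable adapted process in a separable Hilbert space $E$. Let $\|\cdot\|$ be the norm of $L_p(\Omega;E)$, where $p\ge2$, and let $\tau\in(0,2]$.

(a) We have $\big\|\int_s^t(X_r-\mathbb E^{r-\tau}X_r)dr\big\|\lesssim\tau^{1/2}(t-s)^{1/2}\sup_r\|X_r\|$.

(b) Suppose that $|X_r|\le Y$ and that $X$ vanishes outside a random open interval of length $\tau$. Then the left side of (a) is $\lesssim\tau^{3/4}(t-s)^{1/4}\|Y\|_{L_p}$.

(c) Suppose that $\|\mathbb E^{r-h}X_r\|\le Ah^{-\beta}$ for all $r$ and all $h\ge\tau$. Then $\|\int_s^t\mathbb E^{r-\tau}X_rdr\|$ is $\lesssim A(t-s)^{3/4}$ if $\beta=1/4$, and $\lesssim A\log(4/\tau)(t-s)^{1/2}$ if $\beta=1/2$.

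*Proof.* All claims are immediate if $t-s\le\tau$. Otherwise write the integral in (a) as an integral over $r\in[s,s+\tau]$ of a sum over the times $r+k\tau$. Apart from possibly the first, the summands are martingale differences, so Burkholder's inequality gives (a).

In (b), at most one of the $X_{r+k\tau}$ is nonzero. The dual Doob inequality bounds the sum of their conditional expectations by $C\|Y\|_{L_p}$.

For (c), telescope over $h=\tau,2\tau,4\tau,\dots$ until $h\ge t-s$. By (a), the integral of $\mathbb E^{r-h}X_r-\mathbb E^{r-2h}X_r$ is $\lesssim Ah^{1/2-\beta}(t-s)^{1/2}$. The final term is at most $A(t-s)^{1-\beta}$. ∎

**Lemma 4.2.** Let $f$ be a continuous random field with $f_0=0$, and let $\beta>0$. If $\|f_{s,t}(x)\|_{L_p}\le A(t-s)^{\beta+3/p}$ for all $s,t,x$, then $\|[\![f]\!]_\beta\|_{L_p}\lesssim A$. Moreover $[f_t]_\kappa\lesssim[\![f]\!]_\beta\,t^{\beta-\kappa/2}$ whenever $\kappa\le1$ and $\kappa<2\beta$.

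*Proof.* We have $f_{s,t}=P_{t-r}f_{s,r}+f_{r,t}$, and $P$ is a contraction on $L_p(\mathbb T)$. Dyadic chaining therefore bounds $\sup_{s<t}(t-s)^{-\beta-1/p}\|f_{s,t}\|_{L_p(\mathbb T)}$ by $CA$ in $L_p(\Omega)$.

Now write $f_{s,t}=\sum_{k\geq0}P_{t-t_{k+1}}f_{t_k,t_{k+1}}$, where $t_k=t-2^{-k}(t-s)$. The two claims follow from $\|P_t\|_{L_p\to L_\infty}\lesssim t^{-1/(2p)}$ and $[P_tz]_\kappa\lesssim t^{-\kappa/2}\|z\|_\infty$. ∎

### 4.2 Gaussian estimates

Throughout, $\zeta$ is a standard Gaussian vector. If $f$ is bounded with spectrum in $\{|k|\ge\rho\}$ and $\pi$ is a polynomial, then for every $M$,
$$
|\mathbb Ef(\zeta)\pi(\zeta)|\le C_{M,\pi}\,\rho^{-M}\|f\|_\infty. \tag{4.1}
$$
Indeed, $f$ is tested only against the high-frequency part of a Schwartz function.

**Lemma 4.3.** Let $h_1,h_2\in L_2([0,1]\times\mathbb T)$ satisfy $\|h_1\|^2\gtrsim\tau_j^{1/2}$ and $|\langle h_1,h_2\rangle|\le\|h_1\|^2$. For $x_i,a_i\in\mathbb R^m$ put $X_i=x_i+\sigma(a_i)\xi(h_i)$. Let $f_1,f_2$ be bounded by one, with spectra in $\{|k|\ge\lambda_j/2\}$ and $\{|k|\le2^{-K}\lambda_j\}$ respectively. Let $\Pi$ belong to the sum of the Wiener chaoses of order at most two. Then, for every $M$,
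$$
|\mathbb Ef_1(X_1)f_2(X_2)|\lesssim_M\lambda_j^{-M},\qquad |\mathbb Ef_1(X_1)\Pi|\lesssim_M\lambda_j^{-M}\|\Pi\|_{L_2}.
$$

*Proof.* Put $\zeta=\xi(h_1)/\|h_1\|$ and condition on the part of the noise orthogonal to $h_1$. By the choice of $K$, the product $f_1(X_1)f_2(X_2)$, as a function of $\zeta$, has spectrum outside the ball of radius $\|h_1\|\lambda_j/(4\Lambda)\gtrsim\lambda_j^{\varepsilon/4}$. Also, $\mathbb E(\Pi|\zeta)$ is a polynomial of degree at most two with coefficients $O(\|\Pi\|_{L_2})$. Apply (4.1) in both cases. ∎

Define $\nu=\nu(t,x)=\frac12\int_{\mathbb R}q_t(y)|x-y|\,dy$ and $\ell=\sqrt t+|x|$, so that $\nu\asymp\ell$. Since $\partial_t\nu=q_t$ and $\nu(0,x)=|x|/2$, for $\mu>0$ we have
$$
\int_{\mathbb R}\int_0^\infty q_t(x)e^{-\mu\nu(t,x)/2}\,dt\,dx=\int_{\mathbb R}\frac2\mu e^{-\mu|x|/4}dx=\frac{16}{\mu^2}. \tag{4.2}
$$

**Lemma 4.4.** Let $\Psi_t=\int_0^tP_{t-r}\xi(dr)$. For $0<t\le h\le1$ and $x\in\mathbb R$,
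$$
\Psi_{h-t}(y+x)-\Psi_h(y)=\beta\Psi_h(y)+\varrho\zeta,
$$
where $\zeta$ is independent of $\Psi_h(y)$, $|\beta|\lesssim\ell h^{-1/2}$ and $|\varrho-\sqrt\nu|\lesssim\ell h^{-1/4}$.

*Proof.* Let $\nu_h$ be the variance of one component of the left side. We claim that $|\nu_h-\nu|\lesssim\ell^2h^{-1/2}$ and $\nu_h\lesssim\ell$. If $\ell\ge\sqrt h/2$, this follows from $\nu_h\lesssim\sqrt h$. Otherwise compare
$$
\nu_h=\int_0^tp_r(0)dr+\int_t^{2h-t}(p_r(0)-p_r(x))dr+O(th^{-1/2})
$$
with
$$
\nu=\int_0^tq_r(0)dr+\int_t^\infty(q_r(0)-q_r(x))dr .
$$
On $[-1/2,1/2]$ the function $p_r-q_r$ is even and bounded in $C^2$, uniformly in $r\le2$. Also $q_r(0)-q_r(x)\lesssim x^2r^{-3/2}$. This proves the claim.

The lemma now follows from $2\beta\mathsf v(h)=\mathsf v(h-t)-\mathsf v(h)-\nu_h$ and $\varrho^2=\nu_h-\beta^2\mathsf v(h)$. ∎

## 5 The conditional mean of the drift

In this section $u$ is a renormalised or a classical solution, so that $\sum_jA_j<\infty$. We allow $u_0$ to be $\mathscr F_0$-measurable, provided $N(u_0)$ has all moments.

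### 5.1 Freezing the coefficient

Write the $j$-th term of the series in (3.4) as $M^j+G^j$, where
$$
G^j_t=\int_0^tP_{t-r}\mathbb E^{r-\tau_j}B_j(u_r)\,dr .
$$
Lemma 4.1(a), interpolated with the trivial bound $\lambda_j^2(t-s)$, and Lemma 4.1(c) give
$$
\|M^j_{s,t}(x)\|_{L_p}\lesssim\lambda_j^{-\delta/2}(t-s)^{1/2+\delta/16},\qquad \|G^j_{s,t}(x)\|_{L_p}\lesssim A_j(t-s)^{3/4}. \tag{5.1}
$$
Set
$$
\mathbf N=N(u_0)+[\![V]\!]_{(1-\varepsilon)/4}+\sum_j[\![M^j]\!]_{1/2},\qquad \mathbf A=\sum_j[\![G^j]\!]_{3/4-\varepsilon},
$$
and $R_{s,h}=\|\mathbf N+h^{1/4}\mathbf A\|_{8|s}$. By Lemma 4.2, for $p\ge3/\varepsilon$ and $d=|t-s|^{1/2}+|x-y|$,
$$
\begin{gathered}
\|\mathbf N\|_{L_p}\lesssim\|N(u_0)\|_{L_p},\qquad \|\mathbf A\|_{L_p}\lesssim\sum_jA_j,\\
|u_t(x)-u_s(y)|\lesssim\mathbf Nd^\gamma+\mathbf Ad,\qquad N(u_t)\lesssim\mathbf N+t^{1/4}\mathbf A .
\end{gathered}\tag{5.2}
$$

The process *frozen at* $(s,y)$ is
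$$
\bar u_r=P_{r-s}u_s+\sigma(u_s(y))\int_s^rP_{r-r'}\xi(dr').
$$
It is Gaussian given $\mathscr F_s$. For $h\in[\tau_j,2]$ and $r\in[s,s+h]$,
$$
\begin{aligned}
\|u_r(y+x)-u_s(y)\|_{8|s}&\lessapprox R_{s,h}\,(h^{1/4}+|x|h^{-1/4}),\\
\|(u_r-\bar u_r)(y+x)\|_{8|s}&\lessapprox R_{s,h}\,(h^{1/2}+|x|).
\end{aligned}\tag{5.3}
$$
The first bound follows from (5.2). In the second, the drift contributes at most $\mathbf Nh^{1/2}+\mathbf Ah^{3/4-\varepsilon}$. The stochastic integral is estimated by the first bound and the conditional Burkholder–Davis–Gundy (BDG) inequality.

### 5.2 The leading term

Fix $j$ and write $\tau=\tau_j$. If $j\le K$, set $F_{j,h}=0$. Otherwise, for $h\in[\tau,1]$, $a\in\mathbb R^m$ and $z\in C(\mathbb T)$, let $\bar z_r=P_rz+\sigma(a)\Psi_r$ and $X=\bar z_h(y)$. With $\zeta$ independent of $\Psi$, define
$$
F_{j,h}(a,z)(y)=\int_0^\tau\!\!\int_{\mathbb R}q_t(x)\,\mathbb E\Big[\nabla b_j(X)\Big\{\tilde b_j\big(\bar z_{h-t}(y+x)\big)-\tilde b_j\big(X+\sqrt{\nu}\,\sigma(a)\zeta\big)\Big\}\Big]dx\,dt .
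$$
We abbreviate $F_{j,h}(z)(y)=F_{j,h}(z(y),z)(y)$. The aim of this section is the following expansion.

**Proposition 5.1.** For $\tau\le h\le r$ and $s=r-h$,
$$
\big|\mathbb E^sB_j(u_r(y))-F_{j,h}(u_s)(y)\big|\lessapprox\lambda^{-\delta}\big(R_{s,h}^2+\mathbb E^s\mathbf A\big). \tag{5.4}
$$
For $h=\tau$ we also have
$$
|\mathbb E^sB_j(u_r(y))|\lessapprox\lambda^{1-\delta}R_{s,\tau}. \tag{5.5}
$$

We first estimate $F$.

**Lemma 5.2.** There is an operator $\mathcal M=\mathcal M_{j,h}$ of convolution with a probability measure of first absolute moment $O(\sqrt h)$ with the following property. Put $\mathcal N=1+h^{-1/4}\inf_{a'\in\mathbb R^m}\mathcal M|z-a'|(y)$. Then $F=F_{j,h}(a,z)(y)$ satisfies
$$
|F|+|\partial_aF|\lessapprox\lambda^{-\delta}h^{-1/4}\mathcal N,\qquad |\partial_zF[w]|\lessapprox\lambda^{-\delta}h^{-1/2}\mathcal N\,\mathcal M|w|(y). \tag{5.6}
$$
In particular, since $\mathcal N\lessapprox N(z)$,
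$$
\|F_{j,h}(z)-F_{j,h}(z')\|_H\lessapprox\lambda^{-\delta}h^{-1/2}\,(N(z)\vee N(z'))\,\|z-z'\|_H . \tag{5.7}
$$

*Proof.* Put $S=\sigma(a)$, $\mu=P_hz(y)$ and $\mu'=P_{h-t}z(y+x)-\mu$. By Lemma 4.4, the expectation in the definition of $F$ equals
$$
\Phi=\mathbb E\Big[\nabla b_j(X)\big\{\tilde b_j(X+\sqrt\nu S\zeta+Z)-\tilde b_j(X+\sqrt\nu S\zeta)\big\}\Big],
$$
where
$$
Z=\mu'+\beta(X-\mu)+(\varrho-\sqrt\nu)S\zeta,\qquad \|Z\|_{L_2}\lesssim|\mu'|+\ell h^{-1/4}.
$$
Write $\Phi$ as an integral against the density of $(X,\zeta)$. The logarithmic derivatives of this density in $\mu$ and in $S$ have $L_2$ norms $O(h^{-1/4})$ and $O(1)$. Differentiating the integrand as well, and using (3.2), we get
$$
|\Phi|+|\partial_a\Phi|+h^{1/4}|\partial_\mu\Phi|\lesssim\lambda^{6-2\delta}(1+\lambda\sqrt\ell)(|\mu'|+\ell h^{-1/4}),\qquad|\partial_{\mu'}\Phi|\lesssim\lambda^{6-2\delta}.
$$
Next, for an operator $\mathcal M$ as in the statement,
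$$
\int_0^\tau\!\!\int q_t(x)(1+\lambda\sqrt\ell)\,|\mu'|\,dx\,dt\lessapprox\tau^{3/2}h^{-1/2}\mathcal M|z|(y).
$$
For $h<2\tau$ this follows from the triangle inequality. For $h\ge2\tau$ it follows from
$$
|q_{h-t}(y'+x)-q_h(y')|\lesssim\ell h^{-1/2}\Big(q_{2h}(y')+\int_0^1q_{2h}(y'+\vartheta x)d\vartheta\Big).
$$
By averaging with $P_h$ we may assume $P_h\le2\mathcal M$. The quantity $\mu'$ is linear in $z$ and vanishes on constants. Since $\lambda^6\tau^{3/2}\lessapprox1$, (5.6) follows. ∎

### 5.3 Proof of Proposition 5.1

We may assume $j>K$. In Steps 1–4 we take $h=\tau$ and freeze at $(s,y)$. Put
$$
R=R_{s,\tau},\qquad S=\sigma(u_s(y)),\qquad X=\bar u_r(y),\qquad e=u_r(y)-X .
$$
Call a term *negligible* if it satisfies the bound in (5.4).

*Step 1: Taylor expansion.* By (5.3), $\|e\|_{8|s}\lessapprox\lambda^{-2}R$. By Lemma 4.3, $\mathbb E^sb_j(X)$ and $\mathbb E^sg_j(X)$ are $O(\lambda^{-1})$. Together with (3.2), this gives (5.5). It also shows that $\mathbb E^sg_j(u_r(y))$ is negligible and that, up to negligible terms,
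$$
\mathbb E^sb_j(u_r(y))=\mathbb E^s[\nabla b_j(X)e].
$$
We split $e$ into its noise part and its drift part.

*Step 2: the noise part.* This is $\int_s^r\!\int p_{r-r'}(y-y')(\sigma(u_{r'}(y'))-S)\,\xi(dy',dr')$. We have
$$
\sigma(u)-S=\nabla\sigma(u_s(y))[\bar u-u_s(y)]+O\big(|u-\bar u|+|u-u_s(y)|^2\big).
$$
By (5.3), the integral of the error has conditional $L_2$ norm $\lessapprox R^2\tau^{3/4}$. It is negligible after multiplication by $\nabla b_j(X)=O(\lambda^{3-\delta})$. Given $\mathscr F_s$, the integral of the main term lies in the chaoses of order at most two and has norm $\lessapprox R$. Its contribution is negligible by Lemma 4.3.

*Step 3: the drift part.* Consider first the frequencies $i\le j+K$. Replacing $B_i(u)$ by $b_i(\bar u)$ costs
$$
\lessapprox\lambda^{3-\delta}\,\tau\sum_{i\le j+K}\big(\lambda_i^{3-\delta}\tau^{1/2}R+\lambda_i^{1-\delta}\big)\lessapprox\lambda^{-2\delta}R .
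$$
After this replacement, the terms with $i<j-K$ are negligible by Lemma 4.3. The others add up to
$$
\int_0^\tau\!\!\int q_t(x)\,\mathbb E^s\big[\nabla b_j(X)\,\tilde b_j(\bar u_{r-t}(y+x))\big]dx\,dt. \tag{5.8}
$$

Now let $i>j+K$. The terms $G^i_{s,r}$ contribute in total $O(\lambda^{3-\delta}\tau^{3/4-\varepsilon}\mathbb E^s\mathbf A)$, which is negligible. To treat $M^i_{s,r}$, introduce the martingale $\Xi_{r'}=\mathbb E^{r'}\nabla b_j(X)$. We must integrate
$$
\mathbb E^s\big[\Xi_{r'}\,(1-\mathbb E^{s'})B_i(u_{r'}(y'))\big],\qquad s'=r'-\tau_i, \tag{5.9}
$$
against $p_{r-r'}(y-y')\,dy'dr'$.

If $s'<s$, then $r-r'\ge\tau/2$, so $\Xi_{r'}=O(\lambda^{-1})$ by Lemma 4.3. These times contribute $O(\lambda^{-1}\tau_i\lambda_i^2)$, and the sum over $i$ is negligible.

If $s'\ge s$, then (5.9) equals $\mathbb E^s[(\Xi_{r'}-\Xi_{s'})B_i(u_{r'}(y'))]$. The Lipschitz bound on $\nabla b_j$ gives
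$$
\|\Xi_{r'}-\Xi_{s'}\|_{2|s}\lesssim\lambda^{4-\delta}\tau_i^{1/2}(r-r')^{-1/4}.
$$
Let $X'$ be the value at $(r',y')$ of the process frozen at $(s',y')$. By (3.2) and (5.3),
$$
\|B_i(u_{r'}(y'))-b_i(X')\|_{2|s}\lesssim\lambda_i^{1-\delta+C\varepsilon}R .
$$
Replacing $B_i(u_{r'}(y'))$ by $b_i(X')$ therefore costs
$$
\lesssim\lambda^{4-\delta}\tau^{3/4}R\sum_{i>j}\tau_i^{1/2}\lambda_i^{1-\delta+C\varepsilon}\lessapprox\lambda^{-2\delta}R .
$$
What remains is the conditional covariance of $b_i(X')$ and $\nabla b_j(X)$ given $\mathscr F_{s'}$. This is $O(\lambda_i^{-1})$ by Lemma 4.3, applied at frequency $i$ with $X_1=X'$ and $X_2=X$. The condition on the kernels holds because $\|p_t\|_{L_2}$ decreases in $t$.

Thus $\mathbb E^sb_j(u_r(y))$ equals (5.8) up to negligible terms.

*Step 4: the counterterm.* In $c_j(u_r(y))$, replace the argument by $X$ and the matrix $\sigma(u_r(y))$ by $S$. In conditional mean this costs $\lessapprox(\lambda^{2-2\delta}\tau^{1/2}+\lambda^{1-2\delta}\tau^{1/4})R$, which is negligible. By (4.2),
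$$
16\,\Delta_S^{-2}\tilde b_j(a)=\int_0^\infty\!\!\int q_t(x)\,\mathbb E\tilde b_j(a+\sqrt\nu S\zeta)\,dx\,dt .
$$
By (4.1) the expectation is $O(\lambda^2(\lambda t^{1/4})^{-M})$ for every $M$, so the times $t>\tau$ may be dropped. Subtracting the result from (5.8) proves (5.4) for $h=\tau$.

*Step 5: longer lags.* Choose $\tau=h_0<\dots<h_n=h$ with $h_{k+1}\le2h_k$ and $n\lesssim j$. Put $s_k=r-h_k$, and let $\bar u$ be frozen at $(s_{k+1},y)$. By the Markov property of the linear equation,
$$
F_{j,h_{k+1}}(u_{s_{k+1}})(y)=\mathbb E^{s_{k+1}}F_{j,h_k}\big(u_{s_{k+1}}(y),\bar u_{s_k}\big)(y).
$$
We replace the arguments on the right by $(u_{s_k}(y),u_{s_k})$. By (5.3), (5.6) and the Cauchy–Schwarz inequality, the error is
$$
\lessapprox\lambda^{-\delta}R_{s_{k+1},h}^2\big(h_k^{-1/4}h_k^{1/4}+h_k^{-1/2}h_k^{1/2}\big).
$$
Apply $\mathbb E^s$, use $\mathbb E^sR_{s',h}^2\le R_{s,h}^2$ for $s'\ge s$, and sum over $k$. ∎

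## 6 An a priori estimate and smoothing

In this section $b,g\in C^\infty$, and $u$ is the classical solution started from a deterministic $z\in C^\gamma$. We write $Q_t$ for its transition semigroup.

**Proposition 6.1.** There is $k=k(\delta)\ge1$ such that $A_j\lesssim\lambda_j^{-\delta/2}N(z)^k$ for all $j$ and $p$.

*Proof.* We may assume $p\ge3/\varepsilon$. Put $n_s=\|\mathbf N\|_{8|s}$ and $a_s=\|\mathbf A\|_{8|s}$. We claim that for $r-s\ge\tau=\tau_j$,
$$
|\mathbb E^sB_j(u_r(y))|\lessapprox\lambda^{-\delta}n_s^2\big((r-s)^{-1/4}+a_s\big). \tag{6.1}
$$
On $\{a_s\ge\tau^{-1/4}\}$ this follows from (5.5) and the tower property. In general, (5.4) and (5.6) bound the left side by
$$
\lessapprox\lambda^{-\delta}\big(h^{-1/4}(n_s+h^{1/4}a_s)^2+a_s\big).
$$
This holds almost surely for all $h\in[\tau,r-s]$ at once, since the left side of (6.1) does not involve $h$. On $\{a_s<\tau^{-1/4}\}$ we take $h=\min(r-s,a_s^{-4})$, which proves the claim.

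The right side of (6.1) is linear in $a_s$, and the moments of $n_s$ are bounded independently of the $A_i$. In particular $\mathbb P(n_s>\lambda^\varepsilon N(z))\lesssim\lambda^{-3p}$. On this event we use $|B_j|\lesssim\lambda^2$, and on its complement we use (6.1) and (5.2). This yields
$$
A_j\lesssim\min\Big\{\lambda_j^2,\ \lambda_j^{-\delta/2}N(z)^2\Big(1+\sum_iA_i\Big)\Big\}.
$$
Choose $J$ so that $\lambda_J^{\delta/2}$ is a large multiple of $N(z)^2$. Sum the first bound over $j\le J$ and the second over $j>J$. As $\sum_iA_i$ is finite, we obtain $\sum_iA_i\lesssim N(z)^{8/\delta}$, and the proposition follows. ∎

Let $\phi$ solve the driftless equation from $z$, and let $Q^0$ be its semigroup. Put $\eta=\delta/16$. Proposition 6.1, (5.1), (5.2) and Grönwall's inequality give
$$
\begin{gathered}
\|N(\phi_h)\|_{L_p}\lesssim N(z),\qquad\|N(u_h)\|_{L_p}\lesssim N(z)+h^{1/4}N(z)^k,\\
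\|u_h-\phi_h\|_{L_2(\Omega;H)}\lesssim h^{1/2+\eta}N(z)^k .
\end{gathered}\tag{6.2}
$$
We also use the Bismut–Elworthy–Li estimate for equations with Lipschitz coefficients and boundedly invertible diffusion, in the form
$$
|Q^0_h\psi(z)-Q^0_h\psi(z')|\lesssim h^{-1/2}\|z-z'\|_H\int_0^1\big(Q_h^0\psi^2(\vartheta z+(1-\vartheta)z')\big)^{1/2}d\vartheta . \tag{6.3}
$$
It follows by applying Cauchy–Schwarz to the derivative formula in [PZ] and passing to Lipschitz coefficients as is done there. It extends from bounded continuous to Borel $\psi$ by density.

For Borel $f:C^\gamma\to\mathbb R$ define
$$
|f|_l=\sup_z\frac{|f(z)|}{N(z)^l},\qquad \operatorname{Lip}_lf=\sup_{z\ne z'}\frac{|f(z)-f(z')|}{(N(z)\vee N(z'))^l\,\|z-z'\|_H}.
$$

**Lemma 6.2.** For every $l\geq0$ there is $l'$ such that, for $t\in(0,1]$,
$$
\operatorname{Lip}_{l'}Q_tf\lesssim t^{-1/2}|f|_l,\qquad \operatorname{Lip}_{l'}Q_tf\lesssim|f|_l+\operatorname{Lip}_lf .
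$$

*Proof.* Take $l'=kl+k/(2\eta)$. The drift is Lipschitz, so both bounds hold with constants depending on its Lipschitz norm. We have to remove this dependence.

Fix $z,z'$, put $\rho=N(z)\vee N(z')$, and let $h_*=(\vartheta\rho^{-k})^{1/\eta}$ with $\vartheta>0$ small. For $h_0\le t\wedge h_*$, telescoping gives
$$
Q_tf=Q^0_{h_0}Q_{t-h_0}f+\sum_{h=h_0/2,\,h_0/4,\dots}Q^0_h\,(Q_h-Q_h^0)\,Q_{t-2h}f .
$$
The remainder of this series tends to zero pointwise by (6.2). Also by (6.2),
$$
|(Q_h-Q^0_h)Q_{t-2h}f|\lesssim h^{1/2+\eta}N^k(N+h^{1/4}N^k)^{l'}\operatorname{Lip}_{l'}Q_{t-2h}f .
$$
Since $h^{1/4}\rho^k\le1$, (6.3) shows that the values of the series at $z$ and $z'$ differ by at most
$$
C\vartheta\rho^{l'}\|z-z'\|_H\sup_{t-h_0\le t'\le t}\operatorname{Lip}_{l'}Q_{t'}f .
$$
The values of the first term differ by at most $Ch_0^{-1/2}\rho^{kl}|f|_l\|z-z'\|_H$.

For the first claim, take $h_0=(t/2)\wedge h_*$. For small $\vartheta$ the series is absorbed into $\sup_tt^{1/2}\operatorname{Lip}_{l'}Q_tf$. For the second claim, take $h_0=t\wedge h_*$ and absorb into $\sup_t\operatorname{Lip}_{l'}Q_tf$. If $h_0=t$, the first term is $Q^0_tf$, which we estimate instead by the Lipschitz continuity of the driftless flow in $L_2(\Omega;H)$. ∎

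We now regard $z\mapsto B_j(z(\cdot))$ as an $H$-valued function.

**Corollary 6.3.** There is $k'$ such that, with $\rho=N(z)\vee N(z')$,
$$
\|Q_hB_j(z)-Q_hB_j(z')\|_H\lesssim\rho^{k'}\|z-z'\|_H\times\begin{cases}\lambda_j^{3-\delta}&\text{for all }h,\\ \lambda_j^{-\delta/2}h^{-1/2}&\text{for }h\ge2\tau_j.\end{cases}
$$

*Proof.* Test against a unit vector of $H$. The first bound follows from (3.2) and the second estimate of Lemma 6.2.

For the other, write $Q_hB_j=Q_{h/2}(F_{j,h/2}+\psi)$, where $\psi=Q_{h/2}B_j-F_{j,h/2}$. Propositions 5.1 and 6.1 give $\|\psi(z)\|_H\lesssim\lambda_j^{-\delta/2}N(z)^{2k}$. Apply the first estimate of Lemma 6.2 to $\psi$. Apply the second to $F_{j,h/2}$, using Lemma 5.2. ∎

## 7 The difference of two solutions

Let $u$ be a renormalised solution. Let $u'$ be a renormalised or classical solution with the same noise, $\sigma$ and initial condition, but possibly different data. Put
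$$
w=u-u',\qquad X^j_r=B_j(u_r)-B_j(u'_r).
$$
In this section and the next, $\|\cdot\|$ is the norm of $L_8(\Omega;H)$. For a time $T_1\le1$ and a stopping time $\theta\le1$, define
$$
w^*=\sup_{t\le T_1\wedge\theta}\|w_t\|_H,\qquad W=\|w^*\|_{L_8},\qquad W_R=\sup_{s\le T_1}\|\mathbf 1_{s<\theta}R_{s,1}w_s\|,
$$
$$
[w]=\sup_{s<t\le T_1}(t-s)^{-1/4}\|\mathbf 1_{t\le\theta}w_{s,t}\| .
$$
These are finite by (5.1). Suppose that $w$ vanishes on $[0,T_0\wedge\theta]$ and that $T_1=T_0+T$. Then chaining, as in Lemma 4.2, gives
$$
W\lesssim T^{1/4}[w]. \tag{7.1}
$$

**Lemma 7.1.** Fix $j$, and put $\tau=2\tau_j$ and $X=X^j$. Suppose that $\|\mathbb E^\theta X_r\|_H\le L\lambda^{3-\delta}w^*$ for all $r\le T_1$, where $L\ge1$ is a constant. Then, for $s<t\le T_1$,
$$
\Big\|\mathbb E^\theta\!\int_s^tP_{t-r}(X_r-\mathbb E^{r-\tau}X_r)dr\Big\|\lessapprox\lambda^{-\delta}\Big((t-s)^{1/4}(LW+W_R)+(t-s)^{1/2}[w]\Big).
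$$

*Proof.* For $r\ge\tau$, let $\bar u$ be the process $u$ frozen at $(r-\tau,y)$, and put
$$
Y_r(y)=b_j(\bar u_r(y))-b_j\big(\bar u_r(y)-P_\tau w_{r-\tau}(y)\big).
$$
For $r<\tau$ put $Y_r=0$. Let $E=X-Y$.

*The term $Y$.* By Itô's formula,
$$
Y_r-\mathbb E^{r-\tau}Y_r=\int_{r-\tau}^r\varphi_{r,r'}\,P_{r-r'}\xi(dr').
$$
Here $\varphi_{r,r'}$ is multiplication by an $\mathscr F_{r'}$-measurable matrix function of size $O(\lambda^{4-\delta}|P_\tau w_{r-\tau}|)$. One of $t-r$ and $r-r'$ is at least $(t-r')/2$. Hence the Hilbert–Schmidt norm satisfies
$$
\|P_{t-r}\varphi_{r,r'}P_{r-r'}\|_{HS}\lesssim\lambda^{4-\delta}\|w_{r-\tau}\|_H\,(t-r')^{-1/4}.
$$
Applying $\mathbb E^\theta$ stops the stochastic integral at $\theta$. By the stochastic Fubini theorem and the BDG inequality, the contribution of $Y$ is
$$
\lesssim\lambda^{4-\delta}\min(\tau,t-s)\,(t-s+\tau)^{1/4}\,W\lessapprox\lambda^{-\delta}(t-s)^{1/4}W .
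$$

*The term $E$.* Since $\mathbb E^\theta$ and $\mathbb E^{r-\tau}$ commute,
$$
\mathbb E^\theta(E_r-\mathbb E^{r-\tau}E_r)=E'_r-\mathbb E^{r-\tau}E'_r,\qquad E'_r=\mathbf 1_{r-\tau<\theta}\,\mathbb E^\theta E_r .
$$
We have $\|E_r'\|_H\lesssim L\lambda^{3-\delta}w^*$. By Lemma 4.1(b), the times $r<\tau$ and $r\in(\theta,\theta+\tau)$ contribute $\lessapprox\lambda^{-\delta}(t-s)^{1/4}LW$.

For $\tau\le r\le\theta$ we have $E'_r=E_r$, and (3.2) gives, at each $y$,
$$
|E_r|\lesssim\lambda^{3-\delta}|w_{r-\tau,r}|+\lambda^{4-\delta}|P_\tau w_{r-\tau}|\,|u_r-\bar u_r|+\lambda^{2-\delta}|w_r| .
$$
Condition on $\mathscr F_{r-\tau}$ in the middle term and use (5.3). This yields
$$
\|\mathbf 1_{\tau\le r\le\theta}E_r\|\lessapprox\lambda^{2-\delta}([w]+W_R+W).
$$
Lemma 4.1(a) supplies the factor $\tau^{1/2}(t-s)^{1/2}$, which completes the proof. ∎

Fix smooth data $(b^n,g^n)\to(b,g)$ as in Theorem 3.3, and let $Q^n$ be the corresponding semigroups. Constants may now also depend on those in (3.3).

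**Lemma 7.2.** Let $u$ be a renormalised solution, and let $f$ be bounded and Lipschitz on $H$. Then $Q^n_{r-s}f(u_s)\to\mathbb E^sf(u_r)$ in $L_1$ for all $s\le r$.

*Proof. Step 1.* Let $u^n$ be the classical solution with data $(b^n,g^n)$, started from $u_{s_0}$ at time $s_0$. We show that for small $T$, uniformly in $s_0$,
$$
\limsup_{n\to\infty}\|u_{s_0+T}-u^n_{s_0+T}\|\lesssim T^{1+\delta/8}. \tag{7.2}
$$
Shift time so that $s_0=0$. The initial condition is then random, with $N(u_0)$ bounded in every $L_p$, and Proposition 6.1 applies conditionally to $u^n$. Take $u'=u^n$, $\theta=1$ and $T_1=T$. By (5.1), and since $B_j^n\to B_j$ uniformly for each $j$,
$$
\Big\|w_{s,t}-\sum_{j\le J}\int_s^tP_{t-r}X^j_rdr\Big\|\lesssim(t-s)^{1/4}\big(W+\lambda_J^{-\delta/2}\big)
$$
for every $J$ and all sufficiently large $n$. The term $W$ comes from the stochastic integral.

The frequencies with $\lambda\le T^{-1/4}$ contribute $\lesssim\sum\lambda^3(t-s)W\lesssim(t-s)^{1/4}W$.

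Let $\lambda>T^{-1/4}$. If a random variable $Z$ is bounded in every $L_p$, splitting at $|Z|=\lambda^\varepsilon$ gives $\|Zw_s\|\lesssim\lambda^\varepsilon W+\lambda^{-3}$. In particular $W_R\lessapprox W+T^{3/4}$. Now apply (5.4) to both processes and use (5.7). Since $F^n_{j,h}\to F_{j,h}$ uniformly, for large $n$ and $2\tau_j\le h\le r\le T$ we get
$$
\|\mathbb E^{r-h}X^j_r\|\lessapprox\lambda^{-\delta}(h^{-1/2}W+1)\le\lambda^{-\delta}h^{-1/2}(W+T^{1/2}).
$$
The hypothesis of Lemma 7.1 holds by (3.2). That lemma and Lemma 4.1(c) give
$$
\Big\|\int_s^tP_{t-r}X_r^jdr\Big\|\lesssim\lambda^{-\delta/2}(t-s)^{1/4}\big(W+T^{1/4}[w]+T^{3/4}\big).
$$
Summing and using (7.1), we obtain
$$
[w]\lesssim T^{1/4}[w]+T^{3/4+\delta/8}+\lambda_J^{-\delta/2}.
$$
For small $T$ the first term is absorbed. Use (7.1) again, and let $n\to\infty$ and then $J\to\infty$, to get (7.2).

*Step 2.* Divide $[s,r]$ into intervals $[t_i,t_{i+1}]$ of length $T$. Let $u^{n,i}$ be the classical solution started from $u_{t_i}$ at time $t_i$. Then
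$$
\mathbb E^sf(u_r)-Q^n_{r-s}f(u_s)=\sum_i\mathbb E^s\big[Q^n_{r-t_{i+1}}f(u_{t_{i+1}})-Q^n_{r-t_{i+1}}f(u^{n,i}_{t_{i+1}})\big].
$$
By Lemma 6.2, (7.2) and Hölder's inequality, the upper limit of the $L_1$ norm is $O(T^{\delta/8})$. Let $T\to0$. ∎

## 8 Proof of well-posedness

**Proof of Theorem 3.3: uniqueness.** Decrease $\delta$ if necessary, so that smooth approximations of the data exist. Let $u,u'$ be renormalised solutions with the same data. By Lemma 7.2 and Corollary 6.3, for $s\le r$,
$$
\|\mathbb E^sX^j_r\|_H\lesssim(N(u_s)+N(u'_s))^{k'}\|w_s\|_H\times\begin{cases}\lambda_j^{3-\delta}&\text{always},\\\lambda_j^{-\delta/2}(r-s)^{-1/2}&\text{if }r-s\ge2\tau_j.\end{cases} \tag{8.1}
$$
By Lemma 4.2, both solutions are almost surely bounded in $C^{\gamma'}$ for some $\gamma'>\gamma$. Hence $N(u_s)$ and $N(u'_s)$ are continuous in $s$. By right continuity of martingales, (8.1) also holds at stopping times $s\le r$.

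Let $\theta$ be the first time that $R_{s,1}+N(u_s)+N(u_s')$ exceeds $\rho$, capped at $1$. By Doob's inequality, $\mathbb P(\theta=1)\to1$ as $\rho\to\infty$.

Suppose that $w=0$ on $[0,T_0\wedge\theta]$, and put $T_1=T_0+T$. By (8.1), the hypothesis of Lemma 7.1 holds with $L=L(\rho)$. Moreover, for $2\tau_j\le h\le r\le T_1$,
$$
\|\mathbb E^{r-h}\mathbb E^\theta X^j_r\|=\|\mathbb E^{(r-h)\wedge\theta}X_r^j\|\lesssim_\rho\lambda_j^{-\delta/2}h^{-1/2}W .
$$
Apply Lemmas 7.1 and 4.1(c) to each frequency, and the BDG inequality to the noise term. For $T_0\le s<t\le T_1$ this gives
$$
\|\mathbf 1_{t\le\theta}w_{s,t}\|\le\|\mathbb E^\theta w_{s,t}\|\lesssim_\rho(t-s)^{1/4}\big(W+T^{1/4}[w]\big).
$$
Times $s<T_0$ do not increase the supremum defining $[w]$. So (7.1) gives $[w]\lesssim_\rho T^{1/4}[w]$. For $T$ small, depending on $\rho$ but not on $T_0$, it follows that $w=0$ on $[0,T_1\wedge\theta]$. Iterate, and let $\rho\to\infty$.

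**Existence and convergence.** By Proposition 6.1 and (5.2), the sequence $(u^n)$ is tight in $C([0,1]\times\mathbb T)$. Take any two subsequences. Along a further subsequence they converge in law, jointly with the noise, to a triple $(u,u',\xi)$. The limit $\xi$ is a white noise for the augmented filtration generated by this triple.

Proposition 6.1 gives
$$
|\mathbb E[Z\,B^n_j(u^n_r(y))]|\lesssim\lambda_j^{-\delta/2}h^{-1/4}\|Z\|_{L_{p/(p-1)}}
$$
for $\tau_j\le h\le r$ and every bounded continuous functional $Z$ of the triple up to time $r-h$. This passes to the limit. As $\varepsilon$ is arbitrary, $u$ and $u'$ satisfy (3.3).

Each term of (3.4) also passes to the limit, and the tails of the series are uniformly small by (5.1). Thus $u$ and $u'$ are renormalised solutions, and so $u=u'$. By the Gyöngy–Krylov criterion [GK, Lemma 1.1], a tight sequence all of whose joint limit laws are carried by the diagonal converges in probability. The limit of $u^n$ is adapted to the noise, and it is a renormalised solution by the argument just given.

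For existence with the original $\delta$, take $(b^n,g^n)$ to be mollifications. They are bounded in the norms of Assumption 3.1, so Proposition 6.1 applies with that $\delta$. ∎

**Proof of Corollary 3.4.** (i) It suffices to show that $g^n=c[b^n]$ converges in $C^{-1+\delta}$ for some $\delta>0$, with a limit depending only on $b$. If $\alpha>-3/2$, this follows from $\|c_j\|_\infty\lesssim\lambda_j^{-3-2\alpha}\|b\|_{C^\alpha}^2$ and bilinearity.

If $m=1$, let $\psi_j=\partial^{-4}b_j$. Symmetrising in $i,j\ge1$ gives
$$
c[b]=16\sigma^{-4}\sum_{|i-j|\le K}\psi_j^{(5)}\psi_i=8\sigma^{-4}\,\partial\sum_{|i-j|\le K}\sum_{l=0}^4(-1)^l\psi_j^{(4-l)}\psi_i^{(l)} .
$$
Each product on the right is $O(\lambda_j^{-2\delta})$, with derivative $O(\lambda_j^{1-2\delta})$. The double sum is therefore $2\delta$-Hölder continuous. Hence $c$ extends continuously from $C^{-2+\delta}$ to $C^{-1+2\delta}$.

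(ii) Take $\mu_l=2^{(K+3)l}$ and
$$
b^n(a)=\sum_{l=1}^n\mu_l^{3/2}(\cos\mu_la_1,\sin\mu_la_1).
$$
Then $c[b^n]=(0,8n)+g^n$, where $g^n=8\sum_{l\le n}(-\sin2\mu_la_1,\cos2\mu_la_1)$ converges in $C^{-1+\delta}$. Since $b^n$ does not depend on $a_2$, the field $u^n_t-(0,8nt)$ is the classical solution with data $(b^n,g^n)$. Apply Theorem 3.3. ∎

## 9 Proof of sharpness

Choose $\kappa\in(3/4,1)$ with $\kappa-3\ge\alpha$, and $\beta\in(\kappa,1)$. Put $\mu_n=\exp(\beta^{-n})$, so that $\mu_{n-1}=\mu_n^\beta$. Any quantity of size $e^{O(n)}$ is $\mu_n^{o(1)}$.

We write $u=(a,v)\in\mathbb R^7\times\mathbb R^2$ and $\mathcal S=\{a=0\}$. Let $v^{[n]}$ be the component of $v$ whose index has the parity of $n$, and let $e^{[n]}$ be the corresponding unit vector.

### 9.1 The clock and the drift

Let $\omega(x)=x^{1/2}\log(1/x)$ for $x>0$, and $\omega(x)=0$ otherwise. Take $v_0=0$ and
$$
a_0(x)=(\omega(x),\omega(-x),0,\dots,0),\qquad|x|\le1/4 .
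$$
Extend $a_0$ so that it is smooth and nonzero on $\mathbb T\setminus\{0\}$. The component $a$ will have no drift.

**Lemma 9.1.** Let $a$ solve the linear stochastic heat equation from $a_0$. Almost surely, $a$ vanishes only at $(0,0)$. Moreover there are constants $c_0\in(0,1/4)$, $C_0\ge4$, $L\ge2C_0$ and a function $\chi\in C_c^\infty(\mathbb R^7\setminus\{0\};[0,1])$ with the following property. Put
$$
\ell_n=L^{-n},\qquad s_n=\ell_n^2/C_0,\qquad t_n=C_0\ell_n^2,\qquad\chi_n(t,x)=\chi\big(a_t(x)/\omega(\ell_n)\big),
$$
$$
\mathcal B_n=\{|t-\ell_n^2|\le c_0\ell_n^2,\ |x|\le c_0\ell_n\}.
$$
Almost surely there is $n_0$ such that:

- for $n\ge n_0$, the function $\chi_n$ is supported in $[s_n,t_n]\times\mathbb T$ and equals one on the concentric double of $\mathcal B_n$;
- for $1\le n<n_0$, it vanishes on $[0,t_{n_0}]\times\mathbb T$.

*Proof.* For $s>0$, cover $[s,1]\times\mathbb T$ by $O(r^{-3})$ parabolic boxes of radius $r$. Almost surely, for small $r$, the oscillation of $a$ on each box is less than $r^{0.45}$. The probability that $|a|\le r^{0.45}$ at some centre is $O(r^{7\cdot0.45-3})$, which tends to zero. This proves the first claim.

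The stochastic convolution is almost surely $O(t^{1/4}\log^{1/2}(1/t))$ as $t\to0$, uniformly in space. Hence, as $\ell=\sqrt t+|x|\to0$,
$$
a_t(x)=\log(1/\ell)\big(\mathsf a(t,x)+o(\ell^{1/2})\big),\qquad\mathsf a(t,\cdot)=q_t*(x_+^{1/2},x_-^{1/2},0,\dots,0).
$$
The function $\mathsf a$ is parabolically homogeneous of degree $1/2$, and $|\mathsf a|\asymp\ell^{1/2}$. Take $\chi=1$ near $\mathsf a(1,0)$, with support so small that there each of the first two coordinates is at least half the norm. Then $\chi_n=1$ on the double of $\mathcal B_n$ for small $c_0$ and large $n$.

If $\chi_n(t,x)\ne0$ and $n$ is large, then $\ell$ is small and $\omega(\ell)\asymp\omega(\ell_n)$, so $\ell\asymp\ell_n$. Also $\min(\mathsf a_1,\mathsf a_2)\gtrsim\ell^{1/2}$. This minimum vanishes at $t=0$, so $t\asymp\ell^2$. The constants here are deterministic, and they determine $C_0$.

Finally, small values of $a_0$ lie on the coordinate axes. So for large $L$ each $\chi_n$ vanishes at sufficiently small times. Increasing $n_0$ gives the last assertion. ∎

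Define
$$
b=\sum_{n\ge1}b^{(n)},\qquad b^{(n)}(a,v)=\mu_n^{3-\kappa}\,\chi\big(a/\omega(\ell_n)\big)\sin(\mu_nv^{[n]})\,e^{[n-1]} .
$$
The sum is locally finite outside $\mathcal S$. By differentiating, or by integrating in $v^{[n]}$, we see that for every $M$,
$$
\|b^{(n)}_j\|_\infty\lesssim_M\mu_n^{3-\kappa}\min(\lambda_j/\mu_n,\ \mu_n/\lambda_j)^M .
$$
Hence $b\in C^{\kappa-3}\subset C^\alpha$.

In $c[b]$, the terms pairing $b^{(n)}$ with itself vanish, because $b^{(n)}$ does not depend on $v^{[n-1]}$. By the last display and $\mu_{n-1}=\mu_n^\beta$, the other terms give $\|c_j\|_\infty=O(\lambda_j^{-M})$ for every $M$. Since $c_j$ has spectrum in a ball of radius $O(\lambda_j)$, it follows that $c[b]\in C^\infty$.

### 9.2 Weak existence and uniqueness

From now on we condition on the noise driving $a$. The $\chi_n$ and $n_0$ become deterministic, and the noise driving $v$ remains white. For $n\ge n_0$, only $b^{(n)}$ acts on $[s_n,t_n]$, so $v^{[n]}$ solves the linear equation there. No drift acts on $[t_{n+1},s_n]$, an interval of length at least $s_n/2$.

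Write $\mu=\mu_n$ and $f=v^{[n]}$. For $s_n\le s\le r\le t_n$,
$$
\mathbb E^se^{i\mu f_r(y)}=e^{-\mu^2\mathsf v(r-s)/2}\,e^{i\mu P_{r-s}f_s(y)}. \tag{9.1}
$$
Let $\varphi$ be an $\mathscr F_{s_n}$-measurable complex function supported in $[s_n,t_n]\times\mathbb T$, and put $I=\mu^{3-\kappa}\iint\operatorname{Im}(\varphi e^{i\mu f})$. Itô's formula gives $I=\mathbb E^{s_n}I+\int_{s_n}^{t_n}\!\int\Theta\,d\xi^{[n]}$, where
$$
\Theta(s,y)=\mu^{4-\kappa}\int_s^{t_n}\!\!\int p_{r-s}(y'-y)\,\mathbb E^s\operatorname{Re}\big(\varphi(r,y')e^{i\mu f_r(y')}\big)\,dy'dr . \tag{9.2}
$$

Take $\varphi(r,y')=\mathbf 1_{r<t}\,p_{t-r}(x-y')\chi_n(r,y')$. Then $I$ is the contribution $D^{(n)}_t(x)$ of $b^{(n)}$ to the mild equation. By (9.1),
$$
|\mathbb E^{s_n}I|\lesssim\mu^{-1-\kappa},\qquad |\Theta(s,y)|\lesssim\mu^{-\kappa}p_{t-s}(x-y).
$$
Thus $\|D^{(n)}_t(x)\|_{L_p}\lesssim\mu^{-\kappa}$ for all $p$. The space–time $C^{1/2}$ norm of $D^{(n)}$ is $O(\mu^3)$. A union bound over a grid of polynomial size therefore gives
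$$
\mathbb E\|D^{(n)}\|_\infty\lesssim\mu_n^{-\kappa/2}. \tag{9.3}
$$

This bound also holds, uniformly in $N$, for the equations with drift $\sum_{n\le N}b^{(n)}$. Their solutions are therefore tight, and every limit point is a weak solution.

Now let $v$ be any solution. By (9.3), at time $t_{n+1}$ it differs from the driftless solution by $o(\ell_n)$ in mean. Apply (6.3) on $[t_{n+1},s_n]$. It shows that the law of $v_{s_n}$ is within $o(1)$, in total variation, of the driftless law. From time $s_n$ on the equation has Lipschitz coefficients. Letting $n\to\infty$ determines the law of $v$ on $[s,1]$ for each $s>0$. This proves uniqueness in law.

### 9.3 Amplification of differences

Let $v,v'$ solve the equation with the same noise from time $s_n$ on, and put $w=v'-v$. Let $\Omega_n$ be the event that
$$
|e^{i\mu_nw^{[n]}}-1|\ge2^{-n}
$$
on at least half of $\mathcal B_n$. It belongs to $\mathscr F_{s_n}$, because $w^{[n]}$ solves the heat equation on $[s_n,t_n]$.

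**Lemma 9.2.** For all large $n$, on the event $\Omega_n\cap\{\|v_{s_n}\|_\infty\vee\|v'_{s_n}\|_\infty\le n\}$,
$$
\mathbb P(\Omega_{n-1}^c\,|\,\mathscr F_{s_n})\lesssim2^{-n}.
$$

*Proof.* All expectations below are conditional on $\mathscr F_{s_n}$. Fix $(t,x)\in\mathcal B_{n-1}$. Up to an $\mathscr F_{s_n}$-measurable term, $w_t^{[n-1]}(x)$ equals $I$ with
$$
\varphi(r,y)=p_{t-r}(x-y)\,\chi_n(r,y)\,\big(e^{i\mu w_r^{[n]}(y)}-1\big).
$$
We have $|\varphi|\le\mu^{o(1)}$, and hence $|\Theta|\le\mu^{-\kappa+o(1)}$. Also $|\varphi|\ge\mu^{-o(1)}$ on half of $\mathcal B_n$. We estimate the quadratic variation $\mathcal Q=\iint\Theta^2$.

*Step 1: $\mathbb E\mathcal Q\ge\mu^{-2\kappa-o(1)}$.* Let $(s,y)\in\mathcal B_n$ and $\bar f=\mathbb Ef$. By (9.2),
$$
2\mu^\kappa\,\mathbb E\big[\Theta(s,y)e^{-i\mu f_s(y)}\big]=\int\varphi(r,y')\,e^{i\mu(\bar f_r(y')-\bar f_s(y))}\,\pi(dr,dy')+O(\mu^{-1}),
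$$
where
$$
\pi(dr,dy')=\mathbf 1_{s<r<t_n}\,\mu^4p_{r-s}(y'-y)\,e^{-\mu^2\operatorname{Var}(f_r(y')-f_s(y))/2}\,dr\,dy' .
$$
The error comes from the conjugate term, which contains a factor at most $e^{-c\mu^2\ell_n}$.

The variance in $\pi$ lies between $c\sqrt{r-s}$ and $C(\sqrt{r-s}+|y'-y|)$. So $\pi$ has mass of order one, and all but $O(\mu^{-1})$ of it lies within parabolic distance $\mu^{-3/2}$ of $(s,y)$. In that region $\chi_n=1$, and the heat solutions $\bar f$ and $w^{[n]}$ have Lipschitz constants at most $\mu^{o(1)}$. The integrand therefore differs from $\varphi(s,y)$ by at most $\mu^{-1/2+o(1)}$. Hence
$$
\|\Theta(s,y)\|_{L_2}\gtrsim\mu^{-\kappa}\big(|\varphi(s,y)|-\mu^{-1/2+o(1)}\big).
$$
Squaring and integrating over the good half of $\mathcal B_n$ proves the claim.

*Step 2: $\operatorname{Var}\mathcal Q\le\mu^{-4\kappa-1+o(1)}$.* By (9.1) and (9.2), $\Theta(s,y)^2$ is a sum of integrals of $e^{\pm i\mu(Y_1\pm Y_2)}$, where $Y_l=P_{r_l-s}f_s(y_l)$. The weights are deterministic and bounded by
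$$
\mu^{8-2\kappa+o(1)}\prod_{l=1,2}p_{r_l-s}(y_l-y)\,e^{-\mu^2\mathsf v(r_l-s)/2}.
$$
Condition on $\mathscr F_{s-h}$, where $s-h\ge s_n$. Since $Y_1$ and $Y_2$ have nonnegative conditional covariance,
$$
|\mathbb E^{s-h}e^{i\mu(Y_1+Y_2)}|\le e^{-\mu^2(\mathsf v(r_1-s+h)-\mathsf v(r_1-s))/2}.
$$
On the other hand, $\mathbb E^{s-h}e^{i\mu(Y_1-Y_2)}$ equals $\exp(i\mu\mathbb E^{s-h}(Y_1-Y_2))$ times a constant in $[0,1]$. Its standard deviation is thus at most that of $\mu\mathbb E^{s-h}(Y_1-Y_2)$, which is
$$
\lesssim\mu\big(|y_1-y_2|+|r_1-r_2|^{1/2}\big)h^{-1/4}.
$$
Integrating against the weights, we find that $\mathbb E^{s-h}\Theta(s,y)^2$ has standard deviation at most $\mu^{-2\kappa-1+o(1)}h^{-1/4}$. Consequently
$$
\big|\operatorname{Cov}\big(\Theta(s-h,y')^2,\Theta(s,y)^2\big)\big|\le\mu^{-4\kappa-1+o(1)}h^{-1/4},
$$
and integration proves the claim.

*Step 3.* By the Dambis–Dubins–Schwarz theorem, on an extension of the probability space,
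$$
I=\mathbb EI+(\mathbb E\mathcal Q)^{1/2}\zeta+E,\qquad\mathbb EE^2=\mathbb E|\mathcal Q-\mathbb E\mathcal Q|\le\mu^{-2\kappa-1/2+o(1)} .
$$
Recall that $\mu_{n-1}=\mu^\beta$ and $\kappa<\beta<\kappa+1/4$. For large $n$ this gives
$$
\mu_{n-1}(\mathbb E\mathcal Q)^{1/2}\ge1,\qquad \mu_{n-1}\|E\|_{L_2}\le4^{-n}.
$$
A Gaussian variable of variance at least one has a uniformly bounded density modulo $2\pi$. Therefore
$$
\mathbb P\big(|e^{i\mu_{n-1}w_t^{[n-1]}(x)}-1|<2^{-n+1}\big)\lesssim2^{-n}.
$$
Average over $(t,x)\in\mathcal B_{n-1}$ and apply Markov's inequality. ∎

**End of the proof of Theorem 3.5.** Suppose that $v=\Phi(\xi)$ is a strong solution. Let $h_N$ be the shift of the noise equal to
$$
\frac{\pi}{\mu_N(s_N-t_{N+1})}\,e^{[N]}\quad\text{on }[t_{N+1},s_N]\times\mathbb T,
$$
and zero elsewhere. Then $\|h_N\|_{L_2}\to0$. It follows that $v'=\Phi(\xi+h_N)$ converges to $v$ uniformly in probability. Indeed, such convergence is clear for continuous cylinder functionals. It extends to measurable ones because the Cameron–Martin densities are bounded in $L_2$.

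By adaptedness, $v'=v$ up to time $t_{N+1}$. Since $v'$ solves the equation with the shifted noise, $w^{[N]}=\pi/\mu_N$ on $[s_N,t_N]$. So $\Omega_N$ holds almost surely. Lemma 9.2 now gives, for every large fixed $n$,
$$
\limsup_{N\to\infty}\mathbb P(\Omega_n^c)\le\mathbb P(\|v\|_\infty>n-1)+C2^{-n}<1 .
$$
But $w\to0$ in probability, so $\mathbb P(\Omega_n)\to0$ as $N\to\infty$. This is a contradiction, and there is no strong solution.

Pathwise uniqueness fails by the Yamada–Watanabe argument. Finally, a limit in probability of solutions of the mollified equations would be a strong solution, so no such limit exists. ∎
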